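\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\mo}{\mathcal O}
\newcommand{\tH}{\widetilde H}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\Jac}{\mathrm{Jac}}
\numberwithin{equation}{section}
\begin{document}

\title[The Hodge conjecture and real multiplication]{The Hodge conjecture for squares of K3 surfaces with real multiplication by $\QQ(\sqrt5)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for the square of every K3 surface with real multiplication by $\QQ(\sqrt5)$ and Picard number different from two, and for infinitely many maximal families with Picard number two. Similar results hold for several other fields. The cycles are obtained by deforming semiregular kernels built from matrix factorizations.
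\end{abstract}

\maketitle

\section{Introduction}

The Hodge conjecture for the square of a complex projective K3 surface $X$ is a statement about one number field, the field of Hodge endomorphisms of the rational transcendental lattice $T_X$. With complex multiplication (CM) this field is spanned by isometries, and the conjecture follows from Buskin's theorem. With real multiplication (RM) the only isometries are $\pm1$, and the conjecture is known only in special cases (cf.\ \ref{ss:known}).

Van Geemen and Sch\"utt \cite{GS} found cycles inducing RM on several explicit families. They observed that these families are often not maximal, and asked what happens on the general member of a maximal one. Moreover, one field can occur in infinitely many unrelated families. Our aim is to construct the cycles without having equations for the surfaces. We obtain the following results, where $\rho$ is the Picard number of $X$.

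\subsection{Theorem}\label{thm:5}
Let $X$ be a K3 surface with RM by $F=\QQ(\sqrt5)$.
\begin{enumerate}
\item If $\rho\neq2$, then the Hodge conjecture holds for $X\times X$.
\item If $\rho=2$, then it holds provided that the 10-dimensional quadratic space $T_X$ over $F$ has Witt index at least $4$ at every finite place of $F$.
\end{enumerate}

\medskip
Part (1) makes no assumption on the lattice or the polarization, and it covers all families of dimension at most $7$. Part (2) concerns the maximal families, of dimension $8$.

\subsection{Theorem}\label{thm:max}
The Hodge conjecture holds for the square of the very general member of each of the following families.
\begin{enumerate}
\item Infinitely many 8-dimensional families of elliptic K3 surfaces with $\Pic(X)=U$ and RM by $\QQ(\sqrt5)$, whose very general members are pairwise non-isogenous.
\item The 8-dimensional family with RM by $\QQ(\sqrt5)$ of \cite[\S5.9]{GS}, and the two 4-dimensional families with RM by $\QQ(\zeta_7+\zeta_7^{-1})$ of \cite[\S5.3]{GS}.
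\end{enumerate}

\medskip
The same method applies to other fields.

\subsection{Theorem}\label{thm:other}
Let $X$ be a K3 surface with RM by $F$. The Hodge conjecture holds for $X\times X$ in each of the following cases.
\begin{enumerate}
\item[(7)] $F=\QQ(\zeta_7+\zeta_7^{-1})$, and either $\rho\geq7$, or $\rho=4$ and $T_X$ has Witt index at least $2$ at every finite place of $F$.
\item[(9)] $F=\QQ(\zeta_9+\zeta_9^{-1})$ and $\rho=13$.
\item[(2)] $F=\QQ(\sqrt2)$ or $\QQ(\sqrt2,\sqrt5)$, and $\rho\geq10$.
\item[(3)] $F=\QQ(\sqrt3)$ or $\QQ(\sqrt6)$, and $\rho\geq14$.
\end{enumerate}

\medskip
For $\QQ(\sqrt5)$, everything comes from one object $K$ in the derived category of $X_0\times X_0$, where $X_0$ is the K3 surface $t^5+x^{10}+y^5+z^2=0$. It is given by the factor $(t-t')(t-\zeta_5t')$ of $t^5-t'^5$. It turns the \emph{entire} Mukai lattice of $X_0$ into a 12-dimensional space over $\QQ(\sqrt5)$, and it is semiregular (Section \ref{s:mf}). After passing to twisted Fourier--Mukai partners, we deform $K$ over the period domain of a subspace containing a copy of $T_X$ (Section \ref{s:general}). Such a subspace exists whenever $\dim_FT_X\leq9$, by the Hasse--Minkowski theorem.

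\subsection{Comment}
We do not prove the conjecture for all K3 surfaces with RM. The remaining surfaces with $\rho=2$ in Theorem \ref{thm:5} are left open, and kernels of the kind used here reach only finitely many fields (Remark \ref{rem:limit}).

In October 2026 OpenAI announced the algebraicity of the Kuga--Satake correspondence \cite{OA1} and, in a companion manuscript \cite{OA2}, the Hodge conjecture for all products of K3 surfaces. The first manuscript was withdrawn on 7 October because of a sign error, and as far as we know the second depends on it. We therefore treat the problem as open. No result of either text is used here.

\section{Hodge structures and quadratic forms}

\subsection{Algebraic morphisms}\label{ss:alg}
All K3 surfaces are complex and projective, and $T_X\subset H^2(X,\QQ)$ is the orthogonal complement of $\Pic(X)$. A morphism of Hodge structures $\psi:T_X\to T_Y$ is \emph{algebraic} if a rational cycle on $X\times Y$ induces it. Linear combinations, compositions and adjoints $\psi^t$ of algebraic morphisms are algebraic.

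By \cite{Za}, $\End_\Hod(T_X)$ is a totally real or a CM field. We say that $X$ has RM by $F$ if this field is $F$, with $F\neq\QQ$ totally real. By the K\"unneth formula and the Lefschetz theorems, the Hodge conjecture holds for $X\times X$ if and only if all elements of $\End_\Hod(T_X)$ are algebraic. We use the theorem of Buskin \cite{Bu} (see also \cite{Hu}): \emph{every Hodge isometry $T_X\to T_Y$ is algebraic.}

\subsection{Earlier work}\label{ss:known}
The fields that occur as RM were determined in \cite{BGS}. The conjecture was proved for double planes branched along six lines by Schlickewei \cite{Sc}, and for $T_X\subset U^3\oplus\langle-m\rangle$ by Floccari \cite{Fl}. The preprint \cite{OA3} treats $T_X\subset U^2\oplus\langle-1\rangle^4$. In all these cases $\dim T_X\leq8$.

Varesco \cite{Va} proved that $\sqrt2$ and $\sqrt3$ are algebraic on surfaces isogenous to one with a symplectic automorphism of order $2$ or $3$. This includes all surfaces with $\rho\geq11$, respectively $\rho\geq15$. Finally, \cite{GS} gives cycles on explicit families, among them a 7-dimensional family with RM by $\QQ(\sqrt5)$ and a 3-dimensional one with RM by $\QQ(\zeta_7+\zeta_7^{-1})$.

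\subsection{Quadratic spaces of K3 type}
Let $F\subset\RR$ be a totally real field, and write $\epsilon$ for the inclusion. If $F$ acts by self-adjoint operators on a rational quadratic space $T$, there is a unique $F$-bilinear form $b$ with
$$(x,y)=\Tr_{F/\QQ}\,b(x,y).$$
We have $T\otimes_\QQ\RR=\bigoplus T_\sigma$, the sum over the real places of $F$. We say that $T$ is of \emph{K3 type} if $T_\epsilon$ has signature $(2,l-2)$, where $l=\dim_FT$, and the other $T_\sigma$ are negative definite. Its period domain is
$$\Omega(T)=\{[\omega]\in\PP(T_\epsilon\otimes\CC):\ (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
The group $O(T,b)$ is dense in $O(T_\epsilon)$, because reflections generate both. Hence all its orbits in $\Omega(T)$ are dense.

A totally real field $F\subset\End_\Hod(T_X)$ is always embedded in $\RR$ by its action on $H^{2,0}(X)$. Then $T_X$ is of K3 type over $F$ (cf.\ \cite{vG}).

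We recall two facts from \cite[66:3, 63:21]{OM}. A quadratic space $A$ over $F$ embeds in another one $B$ if and only if it does so at every place. At a finite place it always embeds if the codimension is at least $3$, and in codimension $2$ it embeds if $\det A\neq-\det B$ modulo squares.

\subsection{Lemma}\label{lem:embed}
Let $V$ be a quadratic space over $F$ of dimension $r\geq6$ such that $V\otimes_\QQ\RR$ has positive index at most $4$. Let $T_0\subset V$ be a plane of K3 type. Let $T$ be of K3 type and dimension $l$, and assume one of the following:
\begin{enumerate}
\item[(i)] $l\leq r-3$;
\item[(ii)] $l=r-2\geq5$, and $T$ embeds in $V$ at every finite place.
\end{enumerate}
Then there is a subspace $T'\subset V$ of K3 type, of dimension at most $\max(l,5)$, which contains $T_0$ and an isometric copy of $T$.

\subsection{Proof}
The positive index of $V_\epsilon$ lies between $2$ and $4$, and that of any other $V_\sigma$ is at most $2$. As $l\leq r-2$, the space $T$ embeds in $V$ at the real places. Hence we may assume $T\subset V$.

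The complement $T^\perp$ has positive index at most $2$ at each real place. If its dimension is at least $3$, weak approximation gives a vector $z\in T^\perp$ with $b(z,z)$ totally negative. Then $T\oplus Fz$ is again of K3 type.

If $r\geq7$, we enlarge $T$ in this way to a space $T'$ of dimension $\max(l,5)$. Then $T_0$ embeds in $T'$, since the codimension is at least $3$.

If $r=6$, we may assume $l=3$. Outside a finite set $\Sigma$ of finite places, $T_0$ and $T$ are unimodular and the residue characteristic is odd, so $T_0$ embeds in $T$. At a place in $\Sigma$ there are at least four square classes, and the ternary space $T^\perp$ represents all but at most one of them. So we can choose $z$ as above such that $T'=T\oplus Fz$ has $\det T'\neq-\det T_0$ at all places in $\Sigma$. Again $T_0$ embeds in $T'$.

In both cases Witt's theorem gives an isometry of $V$ which moves $T'$ to a subspace containing $T_0$.
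\qed

\section{General results on kernels}\label{s:general}

\subsection{Tight kernels}\label{ss:tight}
We write $\tH(X)=H^*(X,\QQ)$ for the Mukai lattice, of signature $(4,20)$, with its weight two Hodge structure. Let $X_0,Y_0$ be K3 surfaces and $K\in D^b(X_0\times Y_0)$. The Mukai vector $v(K)=\ch(K)\sqrt{\td}=\sum a_i\otimes b_i$ defines a morphism of Hodge structures
$$\kappa:\tH(X_0)\longrightarrow\tH(Y_0),\qquad x\longmapsto\sum(a_i,x)\,b_i .$$
It differs from the usual cohomological Fourier--Mukai transform by the Hodge isometry which is $1$ on $H^2$ and $-1$ on $H^0\oplus H^4$. Thus either map can be used to compute the invariants below. Riemann--Roch gives
\begin{equation}\label{eq:RR}
\chi(K,K)=\tr(\kappa^t\kappa).
\end{equation}

Assume that $\kappa^t\kappa$ is semisimple, and that its eigenvalue $\lambda$ on $H^{2,0}(X_0)$ is totally positive. Let $f$ be the minimal polynomial of $\lambda$ and put
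$$F=\QQ(\lambda),\qquad V=\ker f(\kappa^t\kappa),\qquad r=\dim_FV .$$
Then $V$ is a quadratic space over $F$ which contains $T_{X_0}$, and $r$ is the multiplicity of the eigenvalue $\lambda$. We call $K$ \emph{tight} if in addition
$$\Ext^{<0}(K,K)=0\qquad\text{and}\qquad\dim\Ext^2(K,K)\leq46-r .$$

\subsection{Theorem}\label{thm:general}
Let $K$ be tight, with $[F:\QQ]\leq3$, $r\geq6$ and $\dim_FT_{X_0}=2$. Let $X$ be a K3 surface with $F\subset\End_\Hod(T_X)$ such that $T=T_X$ satisfies (i) or (ii) of Lemma \ref{lem:embed}. If $\rho(X)\leq2$, assume that $\lambda$ is a square in $F$.

Then there are a K3 surface $Y$ and an algebraic isomorphism $\psi:T_X\to T_Y$ with $\psi^t\psi=\lambda$. In particular, all elements of $F$ are algebraic on $X$.

\medskip
The proof occupies the rest of this section.

\subsection{Semiregularity}\label{ss:semi}
For a smooth projective variety $Z$ and $E\in D^b(Z)$ there is a trace map
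$$\sr_E:\Ext^2(E,E)\longrightarrow HH_{-2}(Z).$$
Under the Hochschild--Kostant--Rosenberg (HKR) isomorphism it is the semiregularity map of Buchweitz and Flenner \cite{BF1,BF2}. One calls $E$ \emph{semiregular} if $\sr_E$ is injective. We need three facts.

\smallskip
(S1) The trace map is natural for Fourier--Mukai functors. A fully faithful one has a left inverse, so it is injective on $HH_*$ and preserves semiregularity.

\smallskip
(S2) The composition $HH^2(Z)\to\Ext^2(E,E)\to HH_{-2}(Z)$ is the cap product with the Chern character of $E$ \cite[\S6]{BF2}. The HKR isomorphisms twisted by $\sqrt{\td}$ turn the cap product into contraction of polyvector fields with forms \cite{CRV}. They send the Chern character to $v(E)$, and they are compatible with Fourier--Mukai functors \cite{MS}.

\smallskip
(S3) Let $\mathcal Z\to M$ be a smooth proper morphism of complex algebraic spaces with projective fibres, and let $(S,0)\subset M$ be a smooth analytic germ. Let $E\in D^b(Z_0)$ be semiregular with $\Ext^{<0}(E,E)=0$. Suppose that $\ch(E)$ remains a Hodge class over $S$. Then, for all $s\in S$ near $0$, its parallel transport is the Chern character of an object of $D^b(Z_s)$.

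\smallskip
Indeed, by Pridham's theorem \cite[Cor.\ 2.25]{Pr}, the Hodge condition implies that $\sr_E$ kills the obstructions to extending $E$ over the successive infinitesimal neighbourhoods of $0$ in $S$. So $E$ extends formally. Complexes without negative self-extensions form an Artin stack locally of finite type over $M$ \cite{Li}. Lift the formal family to a smooth atlas of this stack. Artin approximation \cite{Ar} then gives a holomorphic map over $M$ from $S$ to the atlas, passing through the same point.

\subsection{Proposition}\label{prop:semi}
A tight kernel is semiregular.

\subsection{Proof}
We use a dimension count, as in Markman's work on Weil classes \cite{Ma}; a count of this kind also appears in \cite{OA1}.

Write $\tH(X_0)\otimes\CC=\CC\omega\oplus\tH^{1,1}\oplus\CC\bar\omega$ with $(\omega,\bar\omega)=1$. Each summand of
$$HH^2(X_0)\cong H^2(\mo)\oplus H^1(\mathcal T)\oplus H^0(\wedge^2\mathcal T)$$
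acts by operators which are skew for the Mukai pairing. Evaluation on $\omega$ is a bijection onto the 22-dimensional space $\tH^{1,1}$. So the operators are the $\xi_u$, $u\in\tH^{1,1}$, given by
$$\xi_u(\omega)=u,\qquad \xi_u(x)=-(u,x)\bar\omega\quad(x\in\tH^{1,1}),\qquad\xi_u(\bar\omega)=0 .$$
The same holds on $Y_0$, with $\omega'$ and $u'$. Write $\kappa\omega=c\,\omega'$, so that $\lambda=|c|^2$.

The pair $(\xi_u,\xi_{u'})$ sends $v(K)$ to the tensor corresponding to $\xi_{u'}\kappa-\kappa\xi_u$. This vanishes if and only if $cu'=\kappa u$ and $\kappa^tu'=\bar cu$, that is,
$$u'=\kappa u/c,\qquad\kappa^t\kappa u=\lambda u .$$
The $\lambda$-eigenspace has dimension $r$ and contains $\omega$ and $\bar\omega$. Hence the solutions form a space of dimension $r-2$, and the map in (S2) has rank at least $44-(r-2)=46-r$. It factors through $\sr_K$, whose source has dimension at most $46-r$.
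\qed

\medskip
A subspace of $\tH(X_0)$ need not lie in $H^2$, so its period domain need not parametrize deformations of $X_0$. The next lemma gets around this.

\subsection{Lemma}\label{lem:twist}
Let $T'\subset\tH(X_0)$ be a non-degenerate subspace of positive index $2$ which contains $T_{X_0}$. Assume that $T'^\perp$ is isotropic over $\QQ$. Then there exist:
\begin{enumerate}
\item a K3 surface $X_1$ and a rational Hodge isometry $\phi:\tH(X_0)\to\tH(X_1)$ such that $\phi(T')$ lies in $H^2(X_1,\QQ)$ and is orthogonal to a nef and big class $h$;
\item a Brauer--Severi variety $p:P\to X_1$, of relative dimension $N-1$, whose deformations over those of $X_1$ are unobstructed;
\item a fully faithful Fourier--Mukai functor $\Psi:D^b(X_0)\to D^b(P)$ whose action on cohomology, normalized to be compatible with Chern characters, is
$$x\longmapsto e^{\xi}\,p^*\big(\phi(x\sqrt{\td})/\sqrt{\td}\,\big),\qquad\xi=c_1(\mathcal T_{P/X_1})/N .$$
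\end{enumerate}

\subsection{Proof}
Choose a primitive integral isotropic vector $e\in T'^\perp$. Complete it to a unimodular hyperbolic plane in $H^*(X_0,\ZZ)$. This gives coordinates $H^*(X_0,\ZZ)=\ZZ\oplus\Lambda\oplus\ZZ$, with $\Lambda$ the K3 lattice and $e=(0,0,1)$.

Choose a rational isotropic $e'\in T'^\perp$ with $(e,e')=-1$. Then $e'=\exp(B)=(1,B,B^2/2)$ for some $B\in\Lambda_\QQ$. The space $\exp(-B)T'$ is orthogonal to $(1,0,0)$ and $(0,0,1)$, so it lies in $\Lambda_\QQ$. Its complement in $\Lambda$ contains a primitive vector $h$ with $h^2>0$.

By the surjectivity of the period map there is a marked K3 surface $X_1$ with period $\exp(-B)\omega$. After changing the marking by a sign and by reflections in $(-2)$-curves, $h$ is nef. Our coordinates now give a Hodge isometry from $H^*(X_0,\ZZ)$ to the $B$-twisted Mukai lattice of $X_1$ \cite{HS1}. We may assume that it preserves the orientation of the positive directions: otherwise compose it with $-1$ on $H^2$ and replace $B$ by $-B$. Let $\phi$ be this isometry followed by $\exp(-B)$. This proves (1).

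By \cite[Thm.\ 0.1]{HS2}, every orientation preserving Hodge isometry of twisted Mukai lattices is induced by a Fourier--Mukai equivalence. So we get $\Phi:D^b(X_0)\to D^b(X_1,\alpha_B)$.

The primitive integral positive multiple of $\exp(B)$ is an isotropic twisted Hodge class of positive rank. By Yoshioka's theorem (\cite{Yo}, \cite[Thm.\ 0.2]{HS2}) it is the Mukai vector of an $\alpha_B$-twisted sheaf which is stable for a generic polarization. As the polarization is generic, each Jordan--H\"older factor for slope stability has $c_1^B/\mathrm{rk}=B$. The double dual of such a factor is a slope stable twisted bundle $A$, of rank $N$ say, with $c_1^B(A)=NB$.

The bundle $A$ is simple, so the traceless part of $\Ext^2(A,A)$ vanishes by Serre duality. Hence $P=\PP(A)$ satisfies (2).

Let $L\subset p^*A$ be the tautological twisted line bundle. The Euler sequence gives $c_1^B(L)=p^*B-\xi$. The functor $\Psi=p^*\Phi(-)\otimes L^{-1}$ is fully faithful and takes values in untwisted complexes. The formula in (3) follows from the multiplicativity of the twisted Chern character \cite[Prop.\ 1.2]{HS1}.
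\qed

\subsection{Proof of Theorem \ref{thm:general}}
Lemma \ref{lem:embed} gives a subspace $T'\subset V$ of K3 type which contains $T_{X_0}$ and a copy of $T_X$. Since $\lambda$ is totally positive, $\kappa(T')\subset\tH(Y_0)$ is non-degenerate of positive index $2$. It contains $T_{Y_0}$.

We check that $T'^\perp$ and $\kappa(T')^\perp$ are isotropic. If $\dim_\QQ T'\leq19$, they are indefinite of dimension at least $5$, and Meyer's theorem applies. Otherwise $T'\cong T_X$ and $\rho(X)\leq2$. Then $\lambda$ is a square, so $\kappa(T')\cong T_X$ as well. By Witt's theorem both complements are isometric to $U_\QQ\oplus\Pic(X)_\QQ$.

Apply Lemma \ref{lem:twist} to $T'$ and to $\kappa(T')$. We get $(X_1,\phi,h,P,\Psi)$ and $(Y_1,\phi',h',P',\Psi')$. The object
$$E=(\Psi\boxtimes\Psi')(K)\in D^b(P\times P')$$
has no negative self-extensions. It is semiregular by Proposition \ref{prop:semi} and (S1). With $u=(\phi\otimes\phi')\,v(K)$ we have
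\begin{equation}\label{eq:chE}
\ch(E)=e^{\xi+\xi'}\,(p\times p')^*\big(u/\sqrt{\td}\,\big).
\end{equation}

Quasi-polarized K3 surfaces form a smooth Deligne--Mumford stack, whose universal family is smooth and proper in algebraic spaces (cf.\ \cite[\S2]{Mau}). Let $M$ and $M'$ be \'etale charts at $(X_1,h)$ and $(Y_1,h')$. By Lemma \ref{lem:twist}(2), we can choose them such that $P$ and $P'$ extend to Brauer--Severi varieties over the two families.

Let $S\subset\Omega(T')$ be a small neighbourhood of the period of $X_0$. For $s=[\omega]\in S$, the vectors $\phi\omega$ and $\phi'\kappa\omega$ are periods orthogonal to $h$ and $h'$. By the local Torelli theorem they determine surfaces $X_s,Y_s$ and an embedding of $S$ in $M\times M'$.

The class $u$ corresponds to the map $\phi'\kappa\phi^{-1}$. For $[\omega]\in S$ and any $x$ we have $(\kappa x,\kappa\omega)=\lambda(x,\omega)$. So this map takes the period of $X_s$ to that of $Y_s$, and it respects their orthogonal complements. Thus $u$ remains a Hodge class over $S$. So do $\xi$, $\xi'$ and the Todd classes, and hence $\ch(E)$.

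After shrinking $S$, fact (S3) shows that \eqref{eq:chE} is algebraic on $P_s\times P'_s$ for all $s\in S$. Therefore $u$ is algebraic on $X_s\times Y_s$.

Finally, the embedding $T_X\subset T'$ sends the period of $X$ to a point of $\Omega(T')$. The orbits of $O(T',b)$ are dense, so we may change the embedding to make this point some $s\in S$. Then $\phi$ restricts to a Hodge isometry $T_X\to T_{X_s}$, which is algebraic by Buskin's theorem. Composing it with $u$ gives an algebraic isomorphism
$$\psi=\phi'\kappa:\ T_X\longrightarrow T_{Y_s},\qquad(\psi x,\psi y)=(\lambda x,y).$$
Hence $\lambda=\psi^t\psi$ is algebraic, and it generates $F$.
\qed

\section{Kernels from matrix factorizations}\label{s:mf}

\subsection{Three K3 surfaces}
Let $W=t^n+G(x,y,z)$, where the variables have weights $w,w_1,w_2,w_3$ as follows:
$$
\begin{array}{c|c|c|l}
n&(w;w_1,w_2,w_3)&d&G\\ \hline
5&(2;1,2,5)&10&x^{10}+y^5+z^2\\
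7&(4;3,7,14)&28&x^7y+y^4+z^2\\
9&(2;1,6,9)&18&x^{18}+y^3+z^2
\end{array}
$$
In each case $W$ has an isolated singularity and degree $d=nw=w+w_1+w_2+w_3$. The minimal resolution $X_0$ of the weighted surface $W=0$ is a K3 surface. We put $\zeta=\zeta_n$ and let $\tau$ be the automorphism $t\mapsto\zeta t$.

\subsection{Lemma}\label{lem:T0}
One has $\dim_\QQ T_{X_0}=[\QQ(\zeta):\QQ]$.

\subsection{Proof}
The primitive cohomology of the weighted surface contains $T_{X_0}$. It is given by the parts of degree $0$, $d$ and $2d$ of the Jacobian ring $\Jac(W)$.

For $n=5,9$ the diagonal symmetry group of $W$ acts on it with one-dimensional eigenspaces. The character of $H^{2,0}$ has order $2n$, and only its Galois conjugates occur in $T_{X_0}$. This gives the claim.

For $n=7$ the part of degree $28$ has basis $tx^8,\ t^2x^2y^2,\ t^3x^3y,\ t^4x^4$. Hence $\dim T_{X_0}\leq6$. Equality holds because $\tau$ makes $T_{X_0}$ a vector space over $\QQ(\zeta_7)$.
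\qed

\subsection{Graded matrix factorizations}\label{ss:mf}
Let $\mathcal C$ be the category of graded matrix factorizations of $W$. In it the grading shift $(d)$ equals $[2]$. Orlov's theorem \cite{Or} identifies $\mathcal C$ with the derived category of the stack $W=0$, and the McKay correspondence \cite{CT} identifies that with $D^b(X_0)$. These equivalences hold at the dg level, so dg endofunctors of $\mathcal C$ are objects of $D^b(X_0\times X_0)$ \cite{To}.

We use the following description of these endofunctors \cite[\S\S3, 5]{BFK}. They form the idempotent completion of the category of factorizations of $W-W'$ which are equivariant for
$$\Gamma=\{(\gamma,\gamma')\in\CC^*\times\CC^*:\ \gamma^d=\gamma'^d\}.$$
Here primes denote a second set of variables. The identity functor is induced, from the diagonal subgroup $\CC^*\subset\Gamma$, from the Koszul factorization of the diagonal. Graphs of automorphisms give pull-back functors, and twisting the grading gives the grading shifts.

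Let $R=\CC[t,t']$, and let $\Delta_G$ be the Koszul factorization of $G-G'$. We view graded modules over $R/(t^n-t'^n)$ as factorizations of $t^n-t'^n$. Then
$$I(Q)=\mathrm{Ind}_{\CC^*}^{\Gamma}(Q\boxtimes\Delta_G)\in D^b(X_0\times X_0)$$
is an exact functor of $Q$. Put $\ell_j=t-\zeta^jt'$ and
$$K=I\big(R/(\ell_0\ell_1)\big).$$

The factorizations $R/(\ell_0\ell_1)$ are known as permutation defects \cite{BR}. Their behaviour under deformation in Calabi--Yau and K3 sigma models is studied in \cite{CR,AGV}, and their relation to Hodge endomorphisms in \cite{AV}. One can regard $K$ as a derived version of the sum of two graphs that induces RM on the dihedral families of \cite[\S4]{GS}.

\subsection{Proposition}\label{prop:K}
The kernel $K$ is tight. It has $F=\QQ(\zeta+\zeta^{-1})$, the number $\lambda$ is a square in $F$, and $\dim_FT_{X_0}=2$. For $n=5,7,9$ one has $r=12,8,6$ respectively.

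\subsection{Proof}
\emph{The action on cohomology.}
The kernel $I(R/(\ell_1)(-w))$ defines an autoequivalence $g$, the composition of $(\tau^*)^{\pm1}$ and the shift $(-w)$. Its power $g^j$ has kernel $I(R/(\ell_j)(-jw))$.

The module $R/(\ell_0\cdots\ell_k)$ has a filtration with quotients $R/(\ell_j)(-jw)$, $0\leq j\leq k$. For $k=n-1$ it is zero as a factorization. Thus on $\tH(X_0)$ the kernel $K$ acts as $1+g$, and
\begin{equation}\label{eq:g}
1+g+\dots+g^{n-1}=0 .
\end{equation}
As $g$ is an isometry, $\kappa^t\kappa$ is conjugate to the semisimple operator $2+g+g^{-1}$.

Let $\varepsilon$ be the eigenvalue of $g$ on $H^{2,0}$. The line $HH^4(\mathcal C)$ is spanned by multiplication by the Hessian of $W$, which is a multiple of $t^{n-2}\,\mathrm{Hess}(G)$ \cite[Thm.\ 5.39]{BFK}. Grading shifts fix this class, so $g$ multiplies it by $\zeta^{\pm2}$. Cap product with it maps $H^{2,0}$ isomorphically onto $H^{0,2}$. Hence $\varepsilon^2=\zeta^{\pm2}$, and by \eqref{eq:g} $\varepsilon$ is a primitive $n$-th root of unity.

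Write $\varepsilon=\eta^2$ with $\eta^n=1$. Then $\lambda=(\eta+\eta^{-1})^2$ is totally positive and generates $\QQ(\zeta+\zeta^{-1})$. Lemma \ref{lem:T0} gives $\dim_FT_{X_0}=2$.

\smallskip
\emph{The Ext groups.}
We give an even morphism its degree as \emph{weight}, and an element of $\mathrm{Hom}(Q,Q'[1](e))$ the weight $e+d/2$. Weights add under tensor products. The group $\Ext^i$ consists of the classes of parity $i$ and weight $id/2$.

Frobenius reciprocity and the K\"unneth formula show that $\Ext^i(K,K)$ is the part of parity $i$ and weight $id/2$ of
\begin{equation}\label{eq:sectors}
\bigoplus_{\gamma\in\mu_d}H_j\otimes\Jac(G_\gamma)\,\theta_\gamma,\qquad\text{where }\gamma^w=\zeta^j .
\end{equation}
The factor $\Jac(G_\gamma)\theta_\gamma$ is the space of morphisms from $\Delta_G$ to its translate by $\gamma$ \cite[Thm.\ 5.39]{BFK}. Here $G_\gamma$ is the restriction of $G$ to the fixed space of $\gamma$. If $\gamma$ moves $k$ of the variables $x,y,z$, then $\theta_\gamma$ has parity $k$ and weight $\sum(d/2-w_i)$, summed over the moved variables.

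The factor $H_j$ is the space of morphisms from $R/(\ell_0\ell_1)$ to $R/(\ell_j\ell_{j+1})$. It is the cohomology of the 2-periodic complex on $R/(\ell_j\ell_{j+1})$ with differentials $\ell_0\ell_1$ and $\ell_2\cdots\ell_{n-1}$. One finds:
\begin{itemize}
\item For $j=0$ it is the even space $R/(\ell_0\ell_1,\ \ell_2\cdots\ell_{n-1})$. The weights $0$ and $(n-2)w$ occur once, and $w,2w,\dots,(n-3)w$ occur twice.
\item For $j=\pm1$ there is one even class in each of the weights $w,2w,\dots,(n-3)w$, and one odd class of weight $d/2-w$.
\item For other $j$ it is the odd space $R/(\ell_0\ell_1,\ \ell_j\ell_{j+1})$, with weights $d/2-2w$, $d/2-w$, $d/2-w$, $d/2$.
\end{itemize}

No weight is negative, so $\Ext^{<0}(K,K)=0$. Note that $\gamma$ acts on $(t,x,y,z)$ with determinant $\gamma^d=1$, so it never moves exactly one variable. A class of weight $0$ requires $j=0$, and $\gamma$ can then move at most $z$. Hence $\gamma=1$, and $\mathrm{Hom}(K,K)=\CC$.

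We claim that $\Ext^1(K,K)=0$, that is, \eqref{eq:sectors} has no odd class of weight $d/2$.
\begin{itemize}
\item If $k=0$, then $\gamma=1$ and all classes are even.
\item If $k=1$, let $w_i$ be the weight of the moved variable. Then $\gamma^{w+w_i}=1$ and $j\neq0$. The class in $H_j$ must be even, so $j=\pm1$ and its weight is $aw$ with $1\leq a\leq n-3$. We get $w_i=aw+e$, where $e$ is the degree of a monomial fixed by $\gamma$. Thus $\gamma^{(a+1)w}=1$. This is impossible, since $\gamma^w$ has order $n$.
\item If $k=2$, let $w_i$ be the weight of the fixed variable. Then $\theta_\gamma$ is even of weight $w+w_i$. The class in $H_j$ must be odd, so $j\neq0$, and its weight can only be $d/2-2w$. Then $w$ is a multiple of $w_i$. Thus $\gamma^w=1$, contradicting $j\neq0$.
\item If $k=3$, then $\theta_\gamma$ already has weight $d/2+w$.
\end{itemize}
Serre duality on the fourfold $X_0\times X_0$ and \eqref{eq:RR} now give
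\begin{equation}\label{eq:ext2}
\dim\Ext^2(K,K)=\chi(K,K)-2=46+2\,\tr(g).
\end{equation}

\smallskip
\emph{The cases $n=5,7$.}
By \eqref{eq:g}, $\tH(X_0)$ is a vector space over $\QQ(\zeta)$ of dimension $a=24/(n-1)$. Hence $\tr(g)=-a$ and $r=2a$. So \eqref{eq:ext2} equals $46-r$, with $r=12$ or $8$.

\smallskip
\emph{The case $n=9$.}
We count the even classes of weight $18$ in \eqref{eq:sectors}. The element $\gamma=1$ gives $1+6\cdot2\cdot2+1=26$ classes, and $\gamma=-1$ gives $4$. The six elements of order $18$ give $2\cdot1+4\cdot2=10$. The elements of order $3$, $6$ and $9$ give none. So $\dim\Ext^2(K,K)=40$, and $\tr(g)=-3$.

By \eqref{eq:g}, the two primitive cube roots of unity are therefore eigenvalues of $g$ of multiplicity $3$. The six primitive ninth roots then have multiplicity $3$ as well. Hence $r=6$, and $40=46-r$.
\qed

\subsection{Lemma}\label{lem:hyp}
For $n=5,7$ the quadratic space $V$ over $F$ is hyperbolic at every finite place.

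\subsection{Proof}
Let $E=\QQ(\zeta)$. We identify $V$ with $\tH(X_0)$, an $E$-vector space of even dimension $a$. Write the Mukai pairing as $\Tr_{E/\QQ}\,h$ with $h$ hermitian, so that $b=\Tr_{E/F}\,h$. Over a non-archimedean local field, hermitian forms are classified by dimension and determinant. So it suffices to show that $\delta=(-1)^{a/2}\det h$ is a norm from $E$ at every finite place of $F$.

The lattice $H^*(X_0,\ZZ)$ is a unimodular $\ZZ[\zeta]$-module, and $E/\QQ$ is unramified away from $n$. At a place not dividing $n$, the class $\delta$ is thus represented by a unit, so it is a norm.

At a real place where $h$ has positive index $p_\sigma$, the sign of $\delta$ is $(-1)^{a/2+p_\sigma}$. We have $\sum p_\sigma=2$ and $a[F:\QQ]=12$, so the product of these signs is $1$. By Hilbert reciprocity, $\delta$ is also a norm at the unique place above $n$.
\qed

\section{Applications}

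\subsection{Proof of Theorems \ref{thm:5} and \ref{thm:other} (7), (9)}\label{ss:proof}
Suppose that $F=\QQ(\zeta_n+\zeta_n^{-1})$ is contained in $\End_\Hod(T_X)$, and put $l=\dim_FT_X$. By Proposition \ref{prop:K} and Theorem \ref{thm:general}, all elements of $F$ are algebraic if $l\leq r-3$. This inequality means $\rho\geq4$ for $n=5$, $\rho\geq7$ for $n=7$, and $\rho\geq13$ for $n=9$. For $n=5$ the Picard number is even, so only $\rho=2$ remains.

In the cases $(n,\rho)=(5,2)$ and $(7,4)$ we have $l=r-2\geq5$. A space of dimension $r-2$ embeds in the hyperbolic space of dimension $r$ if and only if its Witt index is at least $r/2-2$. By Lemma \ref{lem:hyp}, our hypothesis is therefore condition (ii) of Lemma \ref{lem:embed}, and Theorem \ref{thm:general} applies again.

If $F$ is the full endomorphism field, the Hodge conjecture for $X\times X$ follows by \ref{ss:alg}.
\qed

\subsection{Proof of Theorem \ref{thm:max}}
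(1) Take $n=5$. As $V$ comes from a hermitian space, its positive indices at the two real places are even. So they are $(4,0)$ or $(2,2)$, where $\epsilon$ is listed first. Put $c=\sqrt5$ in the first case and $c=-\sqrt5$ in the second.

For every prime $q$, the plane $\langle c,qc\rangle$ embeds in $V$. Its complement $T_q$ is of K3 type and has dimension $10$. Since $\Tr(c)=0$, the plane is isometric to $U^2$ over $\QQ$. By Witt cancellation $T_q\cong U^2\oplus E_8^2$ over $\QQ$, with $E_8$ negative definite.

Thus $\Omega(T_q)$ parametrizes an 8-dimensional family of elliptic K3 surfaces. Its very general member has $\Pic(X)=U$ and RM by $F$ \cite[Lemma 3.2]{vG}. Since $T_q\subset V$, Theorem \ref{thm:5}(2) applies.

A Hodge isometry between two such surfaces preserves $H^{2,0}$, so it is $F$-linear. The determinants $\det T_q=q\det V$ are pairwise distinct in $F^*/F^{*2}$. Hence different primes give non-isogenous surfaces.

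(2) These families are deformations of surfaces with CM by $E=\QQ(\zeta_5)$, respectively $\QQ(\zeta_7)$. So the form $b$ on $T_X$ is the trace of a hermitian form over $E$ of dimension $5$, respectively $3$. At a finite place, a hermitian form of odd dimension is the sum of a hyperbolic form and a line. The Witt index of $b$ is therefore at least $4$, respectively $2$, as required in \ref{ss:proof}.
\qed

\subsection{Proposition}\label{prop:sim}
Let $X$ be a K3 surface. Assume $p=2$ and $\rho\geq9$, or $p=3$ and $\rho\geq13$. Then there are a K3 surface $Y$ and an algebraic isomorphism $\psi:T_X\to T_Y$ with $\psi^t\psi=p$.

\subsection{Proof}
Let $X_0$ be the Fermat quartic, so $\dim T_{X_0}=2$. Changing the signs of two coordinates, or permuting three cyclically, generates a symplectic group $H$ of order $p$. Each non-trivial element of $H$ has $\nu$ isolated fixed points, where $\nu=8$ for $p=2$ and $\nu=6$ for $p=3$ \cite{Ni}.

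Let $Y_0$ be the minimal resolution of $X_0/H$. Let $K$ be the kernel of the induction functor $D^b(X_0)\to D^b([X_0/H])\simeq D^b(Y_0)$. Its adjoint is restriction, so $\kappa^t\kappa=\sum_{h\in H}h^*$. Thus $\lambda=p$, and the Lefschetz fixed point formula gives
$$r=\dim\tH(X_0)^H=\big(24+(p-1)\nu\big)/p,$$
which is $16$ or $12$.

The graph $\Gamma_h$ of $h\neq1$ meets the diagonal transversally in $\nu$ points. By adjunction,
$$\Ext^*(K,K)=\bigoplus_{h\in H}\Ext^*(\mo_\Delta,\mo_{\Gamma_h})=HH^*(X_0)\oplus\CC^{(p-1)\nu}[-2].$$
So $\Ext^2(K,K)$ has dimension $30$ or $34$, which is $46-r$. Hence $K$ is tight. Our assumption on $\rho$ says that $\dim T_X\leq r-3$, and we apply Theorem \ref{thm:general} with $F=\QQ$.
\qed

\subsection{Proof of Theorem \ref{thm:other} (2), (3)}
We argue as in \cite{Va}. Let $a\in\End_\Hod(T_X)$ satisfy $a^2=N$, with $N\in\{2,3,6\}$. Proposition \ref{prop:sim}, applied twice if $N=6$, gives an algebraic $\psi:T_X\to T_Y$ with $\psi^t\psi=N$. Then $\psi a^{-1}$ is a Hodge isometry, hence algebraic. So $a=\psi^t(\psi a^{-1})$ is algebraic. For $F=\QQ(\sqrt2,\sqrt5)$, the element $\sqrt5$ is algebraic by \ref{ss:proof}.
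\qed

\subsection{Remark}\label{rem:limit}
All our kernels are simple and rigid, and the eigenvalues of $\kappa^t\kappa$ are non-negative algebraic integers. For a tight kernel with these properties, \eqref{eq:RR} gives
$$r\,\big(\Tr_{F/\QQ}(\lambda)+1\big)\leq48 .$$
This leaves finitely many $\lambda$. To reach infinitely many fields through Theorem \ref{thm:general}, one would have to look for other kernels, for instance ones with $\kappa^t\kappa$ of negative trace on $V^\perp$.

\end{document}
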